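\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{thmA}{Theorem A}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[Completeness without the ray condition]
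{The completeness theorems of Keldysh and Matsaev without the ray condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $T=A(I+S)$, where $A$ is a compact normal operator, $S$ is compact, and both factors are injective. The classical theorems on the completeness of the root vectors of $T$ require the spectrum of $A$ to lie on finitely many rays. We determine what is true without this requirement. If $S$ is of trace class, then $T$ is complete, and even admits spectral synthesis, whatever $A$ is. No larger symmetrically normed ideal has this property. For each Schatten class $\fS_p$, $1<p<\infty$, we find the exact rate of decay of the eigenvalues of $A$ that forces completeness for all $S\in\fS_p$.
\end{abstract}

\maketitle

\section{INTRODUCTION}

Whether the root vectors of a nonselfadjoint operator span the whole space is one of the oldest questions of spectral theory. It arose in the work of Birkhoff, Tamarkin and Carleman on boundary value problems, and Keldysh \cite{Ke} gave it an abstract form in 1951. His theorem is still the standard tool for elliptic operators and for operator pencils; see the monographs \cite{GK,Mar2}.

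Let $\cH$ be a separable Hilbert space of infinite dimension. We deal with the \emph{weak perturbations}
\begin{equation}\label{T}
T=A(I+S),
\end{equation}
where $A$ is compact and normal, $S$ is compact, and $\ker A=\ker(I+S)=0$. The typical example is the inverse of a relatively compact perturbation of a normal operator with discrete spectrum. One calls $T$ \emph{complete} if its root vectors span a dense subspace. It \emph{admits spectral synthesis} if each closed invariant subspace is the closed span of the root vectors it contains.

By Keldysh's theorem, $T$ is complete if $A$ has finite order (that is, lies in some Schatten class $\fS_p$) and its spectrum is contained in finitely many rays. Matsaev \cite{Mat} showed that for selfadjoint $A$ the finite order can be dropped, provided the singular numbers of $S$ satisfy $\sum s_n(S)/n<\infty$. Both proofs start from directions that are free of spectrum. The problem we address is what becomes of these theorems when the eigenvalues of $A$ are scattered over the plane in an arbitrary way.

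Our method comes from the paper of Putinar and Yakubovich \cite{PY} on invariant subspaces and decomposability. They view the perturbation matrix of a finite rank perturbation of a normal operator as a Cauchy transform. They control it away from the squares that carry too much spectral mass (the \emph{heavy} ones), and cut the plane along curves that avoid these squares. To see the link with completeness, let $Ae_k=\la_k^{-1}e_k$ and let $S$ have rank one. Up to a constant factor, the perturbation determinant is
\[
\psi(z)=1+\sum_k\frac{c_k\la_k}{\la_k-z},\qquad \sum_k|c_k|<\infty .
\]
On a distant annulus, rescaled to unit size, $\psi-1$ is close to the Cauchy transform of a measure of small mass. A vector orthogonal to all root vectors produces an entire function that is small wherever finitely many sums of this kind are small. If the distant annuli can be cut along closed curves on which the sums are small, the function vanishes.

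Two changes in the scheme of \cite{PY} are needed. First, our measures have no regularity, so we must rely on the cancellation in the Cauchy kernel, through Tolsa's theorem \cite{To1}. Second, beyond the trace class there may be no cut at all. We show instead that every path crossing the annulus meets many small discs, on half of each of which the entire function is bounded by one. This forces a definite rate of growth.

The closest earlier result that we know of is due to Baranov \cite{Ba}. Using a functional model in spaces of entire functions, he proved completeness with no condition on the location of the spectrum, for perturbations of rank one of operators $A$ of finite order. Baranov and Yakubovich had treated rank one perturbations of selfadjoint operators \cite{BY1} and of normal operators with lacunary spectrum \cite{BY2}. As far as we know, the case of a general $A$ was open even in rank one. For selfadjoint $A$, spectral synthesis was studied by Markus \cite{Mar1}, and the sharpness of the classical theorems by Matsaev and Mogul'skii \cite{MM}.

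Analytic capacity has recently been applied to two neighbouring questions. Guo, Jiang, Wang and Zhu \cite{GJWZ} estimate Cauchy transforms of vector measures to find invariant subspaces of trace class perturbations of subnormal operators. Eremenko and Zhang \cite{EZ} compare the numbers of zeros and poles of a scalar Cauchy sum with summable residues. Theorem~\ref{thm-trace}(2) below is an operator counterpart of their comparison. Light and heavy squares also appear, earlier, in Thomson's work \cite{Th} on polynomial approximation.

We reach three goals.
\begin{itemize}
\item A Matsaev type theorem. If $S\in\fS_1$, then $T$ admits spectral synthesis for every $A$, and $\fS_1$ is the only symmetrically normed ideal for which this holds (Theorem~\ref{thm-trace}).
\item A Keldysh type theorem. If $A$ has finite order, the condition $s_n(S)=o(n^{-1/2})$ is sufficient, while $s_n(S)=O(n^{-1/2})$ is not (Theorem~\ref{thm-order}).
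\item For each $1<p<\infty$, a necessary and sufficient condition on a majorant of $s_n(A)$ for all weak perturbations with $S\in\fS_p$ to be complete (Theorem~\ref{thm-schatten}).
\end{itemize}

Section 2 states the geometric lemmas. Section 3 introduces the perturbation matrix and states the main results. The lemmas are proved in Section 4 and the positive results in Section 5. Section 6 constructs the examples that show sharpness, and Section 7 lists some questions.

\section{PRELIMINARIES}

We write $B(z,r)$ for the \emph{closed} disc, $|E|$ for the area of a set, and $\|\cdot\|_p$ for the norm of $\fS_p$. The norm of a meromorphic operator function is regarded as a continuous function with values in $[0,\infty]$. The truncated Cauchy transform of a finite complex measure $\tau$ is
\[
C_r(\tau)(z)=\int_{|t-z|>r}\frac{d\tau(t)}{t-z}.
\]
The following is the only deep result that we quote.

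\begin{thmA}[Tolsa; Nazarov, Treil and Volberg]
There is an absolute constant $C_0$ such that every continuum $\Gamma\subset\C$ carries a positive measure $\eta$ with
\[
\eta(\Gamma)\ge C_0^{-1}\diam\Gamma,\qquad \eta(B(z,r))\le r,\qquad
\eta\{|C_r(\tau)|>t\}\le C_0\|\tau\|/t
\]
for all $z\in\C$, all $r,t>0$ and all finite complex measures $\tau$.
\end{thmA}

Indeed, the analytic capacity of $\Gamma$ is at least $\frac14\diam\Gamma$. By \cite{To1} it is comparable to the supremum of the masses of measures $\eta$ on $\Gamma$ that have linear growth and whose Cauchy operator has norm at most one on $L^2(\eta)$. For such measures the weak type estimate holds by \cite{NTV}. See also \cite[Chapters 2, 4 and 6]{To2}.

In the rest of this section $N$ is a normal operator on a finite dimensional space $\cE$, with orthonormal eigenbasis $\{e_k\}$ and eigenvalues $\mu_k$, and $W\ge0$ is an operator on $\cE$. No constant will depend on the dimension. For a \emph{scale} $w>0$ put
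\[
R(z)=W^{1/2}(N-z)^{-1}W^{1/2},\qquad
H_w(W)=\sum_k\min\big(s_k(W),\,s_k(W)^2/w\big).
\]
Since a minimum does not exceed a weighted geometric mean,
\begin{equation}\label{Hp}
H_w(W)\le w^{1-p}\|W\|_p^p,\qquad 1\le p\le2 .
\end{equation}

\begin{lemma}\label{lem-area}
For $t>0$, the set of $z\notin\sigma(N)$ with
$\big\||N-z|^{-1/2}W|N-z|^{-1/2}\big\|>t$ has area at most $12\pi\|W\|_2^2/t^2$.
\end{lemma}

\begin{definition}
A point $\zeta\in\C$ is \emph{clear at scale $w$} if
\[
\big|\{z\in B(\zeta,2w):\ \|R(z)\|>1/8\}\big|\le\pi w^2/2 .
\]
\end{definition}

The next lemma takes the place of the estimate off heavy squares in \cite{PY}.

\begin{lemma}\label{lem-clear}
There is an absolute constant $\delta>0$ with the following property. If $\Gamma$ is a continuum and $H_w(W)\le2\delta\diam\Gamma$, then at least $2\delta\diam\Gamma/w$ discs of radius $w$ are needed to cover the points of $\Gamma$ that are clear at scale $w$.
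\end{lemma}

We keep this meaning of $\delta$ throughout. For an entire function $F$ set
\[
M_F(r)=\max_{|z|\le r}\log^+|F(z)| .
\]

\begin{lemma}\label{lem-growth}
Let $0<w\le1/4$ and $H_w(W)\le\delta$. Let $F$ be an entire function such that $|F|\le1$ almost everywhere on $\{1\le|z|\le2:\ \|R(z)\|\le1/8\}$. Then $M_F(2)\ge2^{\delta/w}M_F(1)$.
\end{lemma}

These three lemmas are proved in Section~\ref{sec-geom}.

\section{THE PERTURBATION MATRIX AND THE MAIN RESULTS}

Let $T$ be as in \eqref{T}. Choose an orthonormal basis with $Ae_k=\la_k^{-1}e_k$ and $|\la_1|\le|\la_2|\le\cdots$, so that $s_k(A)=1/|\la_k|$. Let $n(r)$ be the number of indices $k$ with $|\la_k|\le r$. Put $\wt S=(I+S)^{-1}-I$. Then $s_k(\wt S)\le\|(I+S)^{-1}\|\,s_k(S)$, and
\begin{equation}\label{pencil}
I-zT=(I+\wt S-zA)(I+S).
\end{equation}

With a compact operator $W\ge0$ on $\cH$ we associate the meromorphic function
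\[
G(z)=W^{1/2}(I-zA)^{-1}W^{1/2}.
\]
Suppose that $W\ge|\wt S|+|\wt S^*|$. The polar decomposition gives $\wt S=|\wt S^*|^{1/2}V|\wt S|^{1/2}$ with a partial isometry $V$. Hence $\wt S=W^{1/2}XW^{1/2}$ with $\|X\|\le1$. We call
\[
\Psi(z)=I+G(z)X
\]
the \emph{perturbation matrix}. For $z\notin\{\la_k\}$ it is invertible exactly when $I+\wt S-zA$ is, and then the resolvent identity yields
\begin{equation}\label{resolvent}
W^{1/2}(I+\wt S-zA)^{-1}W^{1/2}=\Psi(z)^{-1}G(z).
\end{equation}
The right hand side has norm at most one wherever $\|G(z)\|\le1/2$. This motivates the following notion.

\begin{definition}
Let $W\ge0$ be any compact operator. An entire function $F$ is \emph{subordinate to $W$} if $|F(z)|\le1$ for all sufficiently large $z\notin\{\la_k\}$ with $\|G(z)\|\le1/2$.
\end{definition}

For $j\ge1$ let $P_j$ be the projection onto the span of the $e_k$ with $2^{j-1}<|\la_k|\le2^{j+2}$, and put $W_j=P_jWP_j$. Distinct projections whose indices are congruent modulo $3$ are mutually orthogonal. Therefore the pinching inequality gives
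\begin{equation}\label{pinch}
\sum_j\|W_j\|_p^p\le3\|W\|_p^p,\qquad 1\le p<\infty .
\end{equation}

\begin{prop}\label{prop-lower}
Let $F$ be subordinate to $W$. There is $j_0$ such that
\[
M_F(2^{j+1})\ge2^{\delta/w}M_F(2^j)
\]
whenever $j\ge j_0$, $0<w\le1/4$ and $H_w(W_j)\le\delta$. If $W\in\fS_1$, then $|F|\le1$ on $\C$.
\end{prop}

\begin{prop}\label{prop-upper}
Suppose $T$ does not admit spectral synthesis. Then there are an operator $W_*\ge0$ of rank at most two, a function $F$ subordinate to $W=|\wt S|+|\wt S^*|+W_*$, and a constant $C$ such that
\[
1\le M_F(r)\le C\,n(Cr)\log r\qquad\text{for all large }r .
\]
\end{prop}

Comparing these two propositions leads to the positive parts of our theorems. They apply to $T^*$ as well, because $T^*$ is similar to $A^*(I+S^*)$. Symmetrically normed ideals $\fS_\Phi$ are understood as in \cite[Chapter III]{GK}.

\begin{theorem}\label{thm-trace}
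\leavevmode
\begin{enumerate}
\item Every weak perturbation \eqref{T} with $S\in\fS_1$ admits spectral synthesis. In particular, it is complete.
\item The eigenvalues of such a perturbation, counted with algebraic multiplicity, can be listed as $1/\la_k'$, $k\ge1$, so that $\la_k'/\la_k\to1$.
\item If $\fS_\Phi\ne\fS_1$, there is a weak perturbation \eqref{T} without eigenvalues for which $S\in\fS_\Phi$ and $\|S\|_\Phi$ is as small as we wish.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm-order}
Let $A$ have finite order. If
\[
\liminf_{n\to\infty}\ \frac1{\log n}\sum_{k\le n}s_k(S)^2=0,
\]
in particular if $s_n(S)=o(n^{-1/2})$, then $T$ admits spectral synthesis. On the other hand, for each $\beta\ge1$ there is a weak perturbation without eigenvalues such that $s_n(A)=O(n^{-\beta})$ and $s_n(S)=O(n^{-1/2})$.
\end{theorem}

\begin{theorem}\label{thm-schatten}
Let $1<p<\infty$, and let $1>a_1\ge a_2\ge\cdots$ be positive numbers tending to zero. Consider all weak perturbations \eqref{T} with $S\in\fS_p$ and $s_n(A)\le a_n$ for every $n$. The following are equivalent.
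\begin{enumerate}
\item All of them admit spectral synthesis.
\item All of them are complete.
\item Each of them has at least one eigenvalue.
\item The series
\begin{equation}\label{series}
\sum_{n\ge2}\frac1n\Big(\frac{\log(1/a_n)}{\log n}\Big)^{p}\ \ (\text{if }p\le2),
\qquad
\sum_{n\ge2}\Big(\frac{\log(1/a_n)}{n}\Big)^{p/2}\ \ (\text{if }p>2)
\end{equation}
diverges.
\end{enumerate}
\end{theorem}

\begin{example}
For $1<p\le2$, the decay $\exp(-(\log n)^\gamma)$ guarantees completeness exactly when $\gamma\ge1-1/p$. For $p>2$ no power decay is enough, and $\exp(-n^\gamma)$ is enough exactly when $\gamma\ge1-2/p$. At $p=1$ the first series in \eqref{series} always diverges, in agreement with Theorem~\ref{thm-trace}.
\end{example}

The papers \cite{BY1,Ba} deal with a wider class of rank one perturbations, called generalized weak perturbations. The finite order of $A$ is unnecessary for these too.

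\begin{corollary}\label{cor-rank1}
Let $A$ be as above, let $a,b\in\cH$, and put $c_k=\la_k\langle a,e_k\rangle\langle e_k,b\rangle$. If $\sum|c_k|<\infty$ and $\sum c_k\ne-1$, then $A+\langle\cdot,b\rangle a$ and its adjoint are complete.
\end{corollary}

\section{PROOFS OF THE GEOMETRIC LEMMAS}\label{sec-geom}

The first proof adapts Rumin's approach \cite{Ru} to the Cwikel--Lieb--Rozenblum inequality; see also Frank \cite{Fr}.

\begin{proof}[Proof of Lemma~\ref{lem-area}]
We may take $t=1$. The set $E$ in question is open and bounded. For $z\in E$, take the first vector $f$ of a fixed dense sequence in $\cE$ with $\langle Wf,f\rangle>\langle|N-z|f,f\rangle$. After normalization we get a measurable family $f_z$ with
\[
\langle|N-z|f_z,f_z\rangle=1,\qquad\langle Wf_z,f_z\rangle>1 .
\]
The function $\|f_z\|^2\le1/\dist(z,\sigma(N))$ is integrable over $E$. Let $Q(z,r)$ be the spectral projection of $N$ for $B(z,r)$. Define $J,J_r:\cE\to L^2(E)$ by
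\[
(Jx)(z)=\langle x,f_z\rangle,\qquad (J_rx)(z)=\langle x,Q(z,r)f_z\rangle .
\]
By the Cauchy--Schwarz inequality, $|(J_rx)(z)|^2\le\langle Q(z,r)|N-z|^{-1}x,x\rangle$. Integrating in $z$ gives $\|J_r\|^2\le2\pi r$. Thus $s_k(J-J_r)\ge s_k(J)-\sqrt{2\pi r}$.

Next, $\int_0^\infty\|f_z-Q(z,r)f_z\|^2\,dr=\langle|N-z|f_z,f_z\rangle=1$. Integrating over $E$ we obtain
\[
|E|=\int_0^\infty\|J-J_r\|_2^2\,dr
\ge\sum_k\int_0^\infty\big(s_k(J)-\sqrt{2\pi r}\big)_+^2\,dr
=\frac{\|J^*J\|_2^2}{12\pi}.
\]
Finally,
\[
|E|\le\int_E\langle Wf_z,f_z\rangle=\tr(WJ^*J)\le\|W\|_2\,(12\pi|E|)^{1/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem-clear}]
Write $W=W'+W''$, where $W'$ is the spectral part of $W$ with eigenvalues greater than $w$. Then $W^{1/2}=(W')^{1/2}+(W'')^{1/2}$, and the measure
\[
\nu=\sum_k\big\langle\big(W'+w^{-1}(W'')^2\big)e_k,e_k\big\rangle\,\delta_{\mu_k}
\]
has mass $H_w(W)$. Let $\eta$ be the measure on $\Gamma$ given by Theorem A. Let $\eps\in(0,1)$ be a small absolute constant, to be fixed in (b).

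(a) \emph{The exceptional points.} Call a disc $B(\zeta,r)$ \emph{heavy} if $\nu(B(\zeta,r))>\eps r$. By the $5r$-covering lemma and the linear growth of $\eta$, the centres of heavy discs form a set of $\eta$-measure at most $5\|\nu\|/\eps$.

Let $c_k=\langle\cdot,(W')^{1/2}e_k\rangle(W')^{1/2}e_k$. We regard these operators as vectors of the Hilbert space $\fS_2(\cE)$; they satisfy $\sum\|c_k\|_2=\tr W'\le\|\nu\|$. Put
\[
\varphi(\zeta)=\sum_{|\mu_k-\zeta|>4w}\frac{c_k}{\mu_k-\zeta}.
\]
Let $g$ be a standard complex Gaussian vector in $\fS_2(\cE)$. For fixed $c$, the mean of $|\langle c,g\rangle|$ is at most $\|c\|_2$, and $|\langle c,g\rangle|\ge\|c\|_2$ with probability at least $1/3$. Apply Theorem A to $\tau=\sum\langle c_k,g\rangle\delta_{\mu_k}$ and take expectations. This gives
\[
\eta\{\|\varphi\|_2>\eps\}\le3C_0\|\nu\|/\eps .
\]

Let $\Gamma_0$ be the set of $\zeta\in\Gamma$ that are not centres of heavy discs and satisfy $\|\varphi(\zeta)\|_2\le\eps$. If $\delta$ is small in terms of $\eps$ and $C_0$, then
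\[
\eta(\Gamma_0)\ge\big(C_0^{-1}-2\delta(5+3C_0)/\eps\big)\diam\Gamma\ge2\delta\diam\Gamma .
\]
A disc of radius $w$ has $\eta$-measure at most $w$. So it remains to show that each $\zeta\in\Gamma_0$ is clear.

(b) \emph{The estimate near $\zeta\in\Gamma_0$.} Put $r_i=2^{i+2}w$. Let $Q_0$ be the spectral projection of $N$ for $B(\zeta,r_0)$, and let $Q_i$, $i\ge1$, be the one for $B(\zeta,r_i)\setminus B(\zeta,r_{i-1})$. None of these discs is heavy, so for $i\ge0$
\begin{equation}\label{light}
\begin{aligned}
\|Q_iW'Q_i\|_2&\le\tr(Q_iW'Q_i)\le\eps r_i,\\
\|Q_iW''Q_i\|_2&\le\big(\tr Q_i(W'')^2Q_i\big)^{1/2}\le(\eps wr_i)^{1/2}\le\sqrt\eps\,2^{-i/2}r_i .
\end{aligned}
\end{equation}
The left hand sides dominate $\|Q_i(W')^{1/2}\|^2$ and $\|Q_i(W'')^{1/2}\|^2$, respectively.

Let $z\in B(\zeta,2w)\setminus\sigma(N)$. For $i\ge1$ we have $\|Q_i(N-z)^{-1}\|\le4/r_i$. Expand $W^{1/2}Q_i(N-z)^{-1}W^{1/2}$ into four terms. By \eqref{light}, each of the three terms involving $W''$ has norm at most $4\sqrt\eps\,2^{-i/4}$. The terms involving only $W'$, summed over $i\ge1$, give $\sum_{|\mu_k-\zeta|>4w}c_k/(\mu_k-z)$. This differs in norm from $\varphi(\zeta)$ by at most
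\[
\sum_{i\ge1}\frac{2w}{(r_i/4)(r_i/2)}\,\eps r_i=4\eps .
\]
Hence $\|W^{1/2}(I-Q_0)(N-z)^{-1}W^{1/2}\|\le1/16$ if $\eps$ is small.

For the remaining part, the polar decomposition of $N-z$ gives
\[
\|W^{1/2}Q_0(N-z)^{-1}W^{1/2}\|\le\big\||N-z|^{-1/2}Q_0WQ_0|N-z|^{-1/2}\big\| .
\]
By \eqref{light}, $\|Q_0WQ_0\|_2\le8\sqrt\eps\,w$. By Lemma~\ref{lem-area}, the right hand side exceeds $1/16$ only on a set of area at most $12\pi\cdot128^2\eps w^2$. For small $\eps$ this is at most $\pi w^2/2$, and so $\zeta$ is clear.
\end{proof}

The chain of maxima in the next proof is Domar's device \cite{Do}.

\begin{proof}[Proof of Lemma~\ref{lem-growth}]
Let $z_0$ maximize $|F|$ on the circle $|z|=1+w$, and let $z_{i+1}$ maximize $|F|$ on $B(z_i,w)$. If $F$ is constant, we take radial outward steps of length $w$. Otherwise $\max_{B(z,w)}|F|-|F(z)|$ has a positive lower bound on $|z|\le2$. In both cases $|z_i|\ge1+w$ for all $i$, and there is a first $m$ with $|z_m|>2-w$.

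The discs $B(z_i,w)$, $i<m$, lie in the annulus $1\le|z|\le2$. They cover the broken line $\Gamma$ with vertices $z_0,\dots,z_m$, and $\diam\Gamma\ge1/2$. By Lemma~\ref{lem-clear}, at least $\delta/w$ of them contain a clear point $\zeta$. Such a disc lies in $B(\zeta,2w)$, so the subharmonic function $u=\log^+|F|$ vanishes on at least half of its area. The mean value inequality then gives $u(z_{i+1})\ge2u(z_i)$. At all other steps $u(z_{i+1})\ge u(z_i)$. Therefore
\[
M_F(2)\ge u(z_m)\ge2^{\delta/w}u(z_0)\ge2^{\delta/w}M_F(1).\qedhere
\]
\end{proof}

\section{PROOFS OF THE COMPLETENESS THEOREMS}

\begin{proof}[Proof of Proposition~\ref{prop-lower}]
On $P_j\cH$ consider the normal operator $N_j=2^{-j}A^{-1}$, and put $R_j(z)=W_j^{1/2}(N_j-z)^{-1}W_j^{1/2}$. For $3/4\le|z|\le3$ we have
\[
(I-2^jzA)^{-1}=z(N_j-z)^{-1}P_j+D_j(z).
\]
Here $D_j(z)$ is diagonal, with entries $1$ on $P_j\cH$ and $\la_k/(\la_k-2^jz)$ elsewhere. The entries are bounded by $4$, and each of them tends to zero as $j\to\infty$, uniformly in $z$. Since $W$ is compact, $\|D_j(z)W^{1/2}\|\to0$ uniformly in $z$. Moreover, $P_jW^{1/2}=W_j^{1/2}V_j$ with a partial isometry $V_j$. Thus for all large $j$
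\begin{equation}\label{local}
\|G(2^jz)\|\le3\|R_j(z)\|+1/8,\qquad 3/4\le|z|\le3 .
\end{equation}
So Lemma~\ref{lem-growth} applies to $N_j$, $W_j$ and $F(2^jz)$, which proves the first assertion.

If $W\in\fS_1$, then $\|W_j\|_1\le\delta$ for large $j$ by \eqref{pinch}. By \eqref{Hp}, every $w\le1/4$ is then allowed. Letting $w\to0$ we find that $M_F(2^j)=0$ for all large $j$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-upper}]
There are an invariant subspace $\cM$ and a vector $x\in\cM$, $\|x\|^2=3$, orthogonal to all root vectors of $T$ in $\cM$. The meromorphic function $(I-zT)^{-1}x$ takes values in $\cM$ for small $z$, hence at all its regular points. The coefficients of its principal parts are therefore root vectors lying in $\cM$. It follows that
\[
F(z)=\langle(I-zT)^{-1}x,x\rangle
\]
is entire. Since $F(0)=3$, we have $M_F\ge1$.

By \eqref{pencil}, $F(z)=\langle(I+\wt S-zA)^{-1}x,y\rangle$ with $y=(I+\wt S)^*x$. Put $W_*=\langle\cdot,x\rangle x+\langle\cdot,y\rangle y$. Then $x$ and $y$ are images under $W^{1/2}$ of vectors of norm at most one. Now \eqref{resolvent} shows that $F$ is subordinate to $W$.

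To bound $F$ from above, let $n=n(4\|I+S\|r)$ and let $\Pi$ be the projection onto the span of $e_1,\dots,e_n$. The operator $T'=(I-\Pi)T$ has norm at most $1/(4r)$. For $|z|\le2r$ write
\[
I-zT=(I-zT')(I-Z(z)),\qquad Z(z)=z(I-zT')^{-1}\Pi T .
\]
The operator $Z(z)$ has rank at most $n$ and norm at most $4r\|T\|$. Put $d(z)=\det(I-Z(z))$. Both $|d|$ and $\|d\,(I-Z)^{-1}\|$ are bounded by $\prod_k(1+s_k(Z))$, see \cite[Chapter V, \S5]{GK}, and hence by $\Lambda=(1+4r\|T\|)^n$. Thus $|dF|\le6\Lambda$ and
\[
\log^+|F|\le\log(6\Lambda)-\log|d| .
\]
Since $d(0)=1$, the mean of $\log|d|$ over $|z|=2r$ is nonnegative. Poisson's inequality gives $M_F(r)\le3\log(6\Lambda)$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-trace}, parts (1) and (2)]
If spectral synthesis failed, Proposition~\ref{prop-upper} would give a function with $M_F\ge1$ subordinate to a trace class operator. This contradicts Proposition~\ref{prop-lower}, and (1) follows.

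For (2), take $W=|\wt S|+|\wt S^*|$ and consider the open set $U=\{\|G\|>1/2\}$. Fix $0<\theta<1/4$. Let $z_0\in U$ and $2^j\le|z_0|\le2^{j+1}$, with $j$ large. Suppose that the component of $U$ containing $z_0$ leaves $B(z_0,\theta|z_0|)$. Then, by \eqref{local}, $\|R_j\|>1/8$ on an arc of diameter at least $\theta$, and so on a neighbourhood of this arc. For small $w$, no point of the arc is clear for $R_j$. Lemma~\ref{lem-clear} gives $\|W_j\|_1>2\delta\theta$, which is false for large $j$. Hence all components of $U$ are bounded, and the one containing $z_0$ has diameter $o(|z_0|)$.

By \eqref{pencil}, $\psi=\det\Psi$ is a nonzero constant multiple of the perturbation determinant $\det\big((I-zA)^{-1}(I-zT)\big)$. Its order at $z$ is the multiplicity of $1/z$ as an eigenvalue of $T$ minus its multiplicity as an eigenvalue of $A$ \cite[Chapter IV, \S3]{GK}. On the open set $\{\|G\|<1\}$, which contains $\C\setminus U$, the function $\psi$ has the holomorphic logarithm $\tr\log\Psi$. So the two multiplicities agree at each point outside $U$. By the argument principle, their sums over each component of $U$ agree as well. Matching the eigenvalues within the components proves (2).
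\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-rank1}]
The adjoint has the same form, so we consider only $L=A+\langle\cdot,b\rangle a$. Let $y$ be orthogonal to its root vectors. Choose $u,v\in\cH$ with $c_k=\langle u,e_k\rangle\langle e_k,v\rangle$. Put $\gamma=1+\sum c_k\ne0$ and $B_z=(I-zA)^{-1}$. Then $1-z\langle B_za,b\rangle=\gamma-\langle B_zu,v\rangle$. For fixed $k$, the function
\[
F(z)=\langle(I-zL)^{-1}e_k,y\rangle
=\langle B_ze_k,y\rangle+\frac{z\langle B_ze_k,b\rangle\,\langle B_za,y\rangle}{\gamma-\langle B_zu,v\rangle}
\]
is entire, and $\|B_ze_k\|=O(1/|z|)$.

Let $t\ge1/|\gamma|$, and let $W$ be the sum of the operators $t\langle\cdot,f\rangle f$ over $f=a,u,v,y$. Where $\|G(z)\|\le1/2$, both $|\langle B_za,y\rangle|$ and $|\langle B_zu,v\rangle|$ are at most $1/(2t)$. Hence $tF/C$ is subordinate to $W$, with $C$ independent of $t$. By Proposition~\ref{prop-lower}, $|\langle e_k,y\rangle|=|F(0)|\le C/t$. As $t$ and $k$ are arbitrary, $y=0$.
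\end{proof}

\begin{proof}[Proof of the positive parts of Theorems~\ref{thm-order} and~\ref{thm-schatten}]
In Theorem~\ref{thm-schatten} the implications (1)$\Rightarrow$(2)$\Rightarrow$(3) are trivial. Here we prove (4)$\Rightarrow$(1), together with the first assertion of Theorem~\ref{thm-order}.

Assume that $T$ does not admit spectral synthesis, and take $W$ and $F$ from Proposition~\ref{prop-upper}. Constants may now depend on $T$, $W$ and $F$. By Propositions~\ref{prop-lower} and~\ref{prop-upper}, there are integers $j_0$ and $q\ge2$ such that, for all large $J$,
\begin{equation}\label{master}
\sum_{j\in\mathcal L}\frac1{w_j}\le C\log\big(J\,n(2^{J+q})\big).
\end{equation}
Here $\mathcal L$ is any set of integers in $[j_0,J]$, and $w_j\in(0,1/4]$ are any scales with $H_{w_j}(W_j)\le\delta$. Given a large $n$, let $J$ be the largest integer with $2^{J+q}<|\la_n|$. Then
\begin{equation}\label{Jn}
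n(2^{J+q})<n,\qquad\log|\la_n|\le J+q+1 .
\end{equation}

(a) \emph{The case $S\in\fS_p$, $1<p\le2$.} Define $w_j$ by $w_j^{p-1}=\delta^{-1}\|W_j\|_p^p+2^{-j}$. Then $H_{w_j}(W_j)\le\delta$ by \eqref{Hp}, and $\sum w_j^{p-1}<\infty$ by \eqref{pinch}. After increasing $j_0$ we may use all $j\in[j_0,J]$ in \eqref{master}. The left hand side is then at least $J-j_0$, so the term $\log J$ can be absorbed:
\[
\sum_{j=j_0}^J\frac1{w_j}\le C_1\log n .
\]
Let $\omega$ be the step function on $(0,\infty)$ that takes the values $w_{j_0},w_{j_0+1},\dots$ on consecutive intervals of lengths $1/w_{j_0},1/w_{j_0+1},\dots$. Then $\omega\in L^p$. Put $\Omega(t)=\int_0^t\omega$. The last inequality gives $J-j_0+1\le\Omega(C_1\log n)$. By \eqref{Jn},
\[
\log|\la_n|\le\Omega(C_1\log n)+C .
\]
Hardy's inequality shows that $\int_0^\infty(\Omega(t)/t)^p\,dt<\infty$. If $s_n(A)\le a_n$, then $\log(1/a_n)\le\log|\la_n|$, and so the first series in \eqref{series} converges.

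(b) \emph{An estimate for arbitrary $S$.} Put $\sigma_n=1+\sum_{k\le n}s_k(S)^2$. For $j\le J$, the range of $P_j$ lies in the span of $e_1,\dots,e_n$. Applying \eqref{pinch} to the compression of $W$ to this span, we get
\[
\sum_{j\le J}\|W_j\|_2^2\le3\sum_{k\le n}s_k(W)^2\le C\sigma_n .
\]
Fix $w\le1/4$. By \eqref{Hp}, $H_w(W_j)\le\delta$ for all $j\le J$ with at most $C\sigma_n/w$ exceptions. Now \eqref{master}, with all scales equal to $w$, gives
\[
J-j_0-C\sigma_n/w\le Cw\log(Jn).
\]
Thus $J\le C(\sigma_n/w+w\log n)$ for large $n$, uniformly in $w$. The choice $w=\frac14\min\big(1,\sqrt{\sigma_n/\log n}\big)$ yields
\begin{equation}\label{HS}
\log|\la_n|\le C\big(\sigma_n+\sqrt{\sigma_n\log n}\,\big)\qquad\text{for all large }n .
\end{equation}

If $A$ has finite order, then $\log|\la_n|\ge c\log n$ for large $n$, with $c>0$. So \eqref{HS} forces $\liminf\sigma_n/\log n>0$. This proves the first assertion of Theorem~\ref{thm-order}.

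If $S\in\fS_p$ with $p>2$, then $\sum(\sigma_n/n)^{p/2}<\infty$ by Hardy's inequality. By \eqref{HS}, $\log|\la_n|\le C(\sigma_n+\log n)$. Hence the second series in \eqref{series} converges whenever $s_n(A)\le a_n$.
\end{proof}

\section{PERTURBATIONS WITHOUT EIGENVALUES}

A weak perturbation is injective, so it has no eigenvalues if it is quasinilpotent. We give two constructions of such operators. The first compares a Volterra convolution operator with its periodic version.

\begin{prop}\label{prop-ex1}
Let $0\le\beta_k\le1/6$ for $k\ge1$, with $\beta_k\to0$ and $\sum\beta_k=\infty$. There is a quasinilpotent weak perturbation \eqref{T} such that, for all $n$,
\[
s_n(A)\le C\exp\Big(-\sum_{k\le\log_2n}\beta_k\Big),\qquad
\sum_{k\le n}s_k(S)\le C\sum_{k\le n}s_k(\diag\beta),
\]
where $C$ is an absolute constant.
\end{prop}

\begin{proof}
We work in $L^2(0,1)$ with the basis $e_n(x)=e^{2\pi inx}$, $n\in\Z$. The operators
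\[
V_kf(x)=2^k\int_0^xe^{-2^k(x-y)}f(y)\,dy
\]
commute and are quasinilpotent. Let $D_k$ be the diagonal operator with entries $d_k(n)=2^k/(2^k+2\pi in)$. Since $V_ke_n=d_k(n)(e_n-e^{-2^kx})$, we have
\begin{equation}\label{rank1}
\langle(D_k-V_k)e_n,e_m\rangle=(1-e^{-2^k})\,2^{-k}d_k(m)d_k(n).
\end{equation}
Put $b(l)=\sum_{k\le l}\beta_k$ and
\[
B_l=\sum_{k\le l}\beta_k(I-D_k),\qquad K_l=\sum_{k\le l}\beta_k(D_k-V_k),\qquad T_l=e^{-B_l-K_l}.
\]
As $B_l+K_l=\sum_{k\le l}\beta_k(I-V_k)$, the operators $T_l$ commute, and $T_l$ has spectral radius $e^{-b(l)}$.

(a) \emph{The normal factor.} Define the integer $\kappa=\kappa(n)\ge0$ by $2^\kappa\le|n|+1<2^{\kappa+1}$. Then
\[
|d_k(n)|\le\min(1,2^{k-\kappa}),\qquad|1-d_k(n)|\le4\pi\,2^{\kappa-k}.
\]
Hence the diagonal entries $g_l(n)$ of $B_l$ have limits $g_\infty(n)$, and
\begin{equation}\label{gl}
\big|g_l(n)-b(\min(l,\kappa(n)))\big|\le C,\qquad 1\le l\le\infty .
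\end{equation}
It follows that $A=\diag(e^{-g_\infty(n)})$ is compact, normal and injective, and that $e^{-B_l}\to A$ in norm. Fewer than $2^{i+1}$ integers $n$ have $\kappa(n)<i$, which gives the stated bound for the singular numbers of $A$.

(b) \emph{The second factor.} The function $Y_l(t)=e^{tB_l}e^{-t(B_l+K_l)}$ solves
\[
Y_l'(t)=-K_l(t)Y_l(t),\quad Y_l(0)=I,\qquad\text{where }K_l(t)=e^{tB_l}K_le^{-tB_l}.
\]
By \eqref{rank1}, $K_l(t)=E_{l,t}\,\Delta_l\,E_{l,-t}^{\top}$. Here $\top$ denotes the transpose, $\Delta_l$ is the diagonal operator on $\ell^2(\N)$ with entries $\beta_k(1-e^{-2^k})$ for $k\le l$ and $0$ for $k>l$, and $E_{l,t}$ is the matrix
\[
E_{l,t}(n,k)=2^{-k/2}d_k(n)\exp\big(t\,[g_l(n)-b(\min(l,k))]\big).
\]
These formulas make sense for $l=\infty$ too. By \eqref{gl} and the bound $\beta_k\le1/6<\frac14\log2$,
\[
|E_{l,t}(n,k)|\le C\,2^{-\kappa(n)/2}\,2^{-|k-\kappa(n)|/4},\qquad|t|\le1 .
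\]
At most $2^{i+1}$ integers $n$ have $\kappa(n)=i$. So, by Young's inequality, the majorant is the matrix of a bounded operator from $\ell^2(\N)$ to $\ell^2(\Z)$.

Thus $\|E_{l,t}\|\le C$. By dominated convergence, $E_{l,t}$ and its entrywise conjugate are strongly continuous in $(l,t)\in(\N\cup\{\infty\})\times[-1,1]$. Also, $\Delta_l$ tends in norm to the compact operator $\Delta_\infty$. Hence $K_l(t)$ tends in norm to $K_\infty(t):=E_{\infty,t}\Delta_\infty E_{\infty,-t}^\top$, uniformly on $[0,1]$. Consequently $Y_l$ converges uniformly to the solution $Y$ of $Y'=-K_\infty(t)Y$, $Y(0)=I$. This solution is invertible, and $\|Y(t)\|\le C$. Put
\[
S=Y(1)-I=-\int_0^1E_{\infty,t}\,\Delta_\infty\,E_{\infty,-t}^\top\,Y(t)\,dt .
\]
This operator is compact. It satisfies the stated bound because the sum of the first $n$ singular numbers is a norm.

Finally, $T_l=e^{-B_l}Y_l(1)$ tends in norm to $T=A(I+S)$. Since $T$ commutes with each $T_l$, its spectral radius is at most $e^{-b(l)}+\|T-T_l\|$, which tends to zero.
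\end{proof}

The second construction is a multiplicative form of Berg's gradual exchange \cite{Be}.

\begin{prop}\label{prop-ex2}
Let $1\le\beta_m\le2^{m-2}$ for $m\ge m_0$, and let $\beta_m=o(2^m)$. There is a quasinilpotent weak perturbation \eqref{T} such that
\[
s_n(A)\le\exp(-\beta_{m_0}-\dots-\beta_m)\qquad\text{for }n\ge2^{m+2},
\]
and $S$ is an orthogonal sum of operators $S_m$, $m\ge m_0$, where $S_m$ acts in dimension $2^{m+1}$ and $\|S_m\|\le C(\beta_m/2^m)^{1/2}$.
\end{prop}

\begin{proof}
Let $\ell_m\ge2$ be the largest power of $2$ not exceeding $(2^m/\beta_m)^{1/2}$. Divide the indices $j=1,2,\dots$ into consecutive groups labelled by $m\ge m_0$, where group $m$ has $2^m/\ell_m$ members. For $j$ in group $m$ put
\[
L_j=\ell_m,\qquad\gamma_j=\beta_m\ell_m2^{-m},\qquad\theta_j=\frac{\pi}{2(L_j-1)}.
\]
Both $\gamma_j$ and $\theta_j$ are at most $C(\beta_m/2^m)^{1/2}$, and the sum of the $\gamma_j$ over group $m$ is $\beta_m$. Set $d_1=1$ and $d_{j+1}=e^{-\gamma_j}d_j$.

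Let $\cH=\bigoplus_j\cH_j$, where $\cH_j$ has an orthonormal basis $x_{j,i},y_{j,i}$, $1\le i\le L_j$. Let $U$ be the bilateral shift that raises the index $i$ by one when $i<L_j$ and satisfies
\[
Ux_{j,L_j}=x_{j+1,1},\qquad Uy_{j+1,L_{j+1}}=y_{j,1},\qquad Uy_{1,L_1}=x_{1,1}.
\]
Let $D=d_j$ on $\cH_j$. Then $T=DU$ is a weighted shift whose weights tend to zero in both directions. So it is quasinilpotent.

Let $\Theta$ rotate the plane of $x_{j,i},y_{j,i}$ through the angle $\theta_j$ when $i\ge2$, and fix it when $i=1$. Put $U'=\Theta U$. Let $x'_{j,i},y'_{j,i}$ be obtained from $x_{j,i},y_{j,i}$ by rotation through $(i-1)\theta_j$. Then $U'$ raises the index $i$ of the primed vectors when $i<L_j$. Since $x'_{j,L_j}=y_{j,L_j}$ and $y'_{j,L_j}=-x_{j,L_j}$, we also have
\[
U'x'_{j+1,L_{j+1}}=y'_{j,1},\qquad U'y'_{j,L_j}=-x'_{j+1,1},\qquad U'x'_{1,L_1}=x'_{1,1}.
\]
Therefore $U'$ commutes with the positive operator $D'$ defined by $D'x'_{j,i}=d_jx'_{j,i}$ and $D'y'_{j,i}=d_{j+1}y'_{j,i}$. So $A=D'U'$ is compact, normal and injective. The groups up to $m$ occupy fewer than $2^{m+2}$ dimensions, and $D'\le D$. This gives the bound for $s_n(A)$.

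We have $T=A(I+S)$ with the invertible factor $I+S=U^*\Theta^*(D')^{-1}DU$. The operator $USU^*=\Theta^*(D')^{-1}D-I$ leaves each $\cH_j$ invariant, and its norm there is at most $\theta_j+e^{\gamma_j}-1$. Collecting the spaces $\cH_j$ by groups finishes the proof.
\end{proof}

\begin{proof}[End of the proofs of Theorems~\ref{thm-trace}, \ref{thm-order} and~\ref{thm-schatten}]
An ideal $\fS_\Phi\ne\fS_1$ contains an operator whose singular numbers are not summable. Apply Proposition~\ref{prop-ex1} to a small multiple $\beta$ of this sequence. Ky Fan's dominance property \cite[Chapter III]{GK} gives $\|S\|_\Phi\le C\|\diag\beta\|_\Phi$. This proves Theorem~\ref{thm-trace}(3).

The example in Theorem~\ref{thm-order} is Proposition~\ref{prop-ex2} with $\beta_m=\beta$ and $m_0$ large.

It remains to prove (3)$\Rightarrow$(4) in Theorem~\ref{thm-schatten}. Write $\alpha(n)=\log(1/a_n)$ and suppose that the series \eqref{series} converges. It suffices to find a quasinilpotent weak perturbation with $S\in\fS_p$ and $s_n(A)=O(a_n)$, since $A$ can then be multiplied by a small constant.

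Let $p\le2$. As $\alpha$ is nondecreasing, $\sum_m(\alpha(2^m)/m)^p<\infty$. Hence the sequence
\[
\beta_k=\min\big(1/6,\ 2\alpha(2^{2k+1})/k\big)
\]
belongs to $\ell^p$. It is not summable. If $2^m\le n<2^{m+1}$ and $m$ is large, then
\[
\sum_{k\le m}\beta_k\ge2\alpha(2^{m+1})\sum_{m/2\le k\le m}\frac1k\ge\alpha(n).
\]
So Proposition~\ref{prop-ex1} gives the example.

Let $p>2$. Now $\sum_m2^m(\alpha(2^m)/2^m)^{p/2}<\infty$. Apply Proposition~\ref{prop-ex2} with $\beta_m=\alpha(2^{m+3})$ and $m_0$ large. Then $S\in\fS_p$, and $s_n(A)\le e^{-\beta_m}\le a_n$ for $2^{m+2}\le n\le2^{m+3}$.
\end{proof}

\section{FINAL REMARKS}

Our arguments say nothing about the convergence of expansions, because the contours behind Theorem~\ref{thm-trace} come with no bound on their length.

\begin{question}
Let $S\in\fS_1$ and let $A$ be arbitrary. Can the root vectors of $T$ be grouped so that the expansion of every vector converges?
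\end{question}

By \eqref{HS}, an incomplete weak perturbation of an operator of finite order satisfies $\sum_{k\le n}s_k(S)^2\ge c\log n$ for large $n$, with some $c>0$.

\begin{question}
What is the best constant $c$, as a function of the order of $A$?
\end{question}

Theorem~\ref{thm-schatten} is sharp among conditions that involve only a majorant of $s_n(A)$. An individual operator can behave much better, as Matsaev's theorem shows.

\begin{question}
Fix $1<p<\infty$. Which geometric property of the eigenvalues of a given $A$ is equivalent to the completeness of all its weak perturbations with $S\in\fS_p$?
\end{question}

\begin{thebibliography}{99}

\bibitem{Ba} A. D. Baranov, \emph{Spectral theory of rank one perturbations of normal compact operators}, Algebra i Analiz 30 (2018), no. 5; arXiv:1804.02349.

\bibitem{BY1} A. D. Baranov, D. V. Yakubovich, \emph{Completeness and spectral synthesis of nonselfadjoint one-dimensional perturbations of selfadjoint operators}, Adv. Math. 302 (2016), 740--798.

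\bibitem{BY2} A. D. Baranov, D. V. Yakubovich, \emph{Completeness of rank one perturbations of normal operators with lacunary spectrum}, J. Spectr. Theory 8 (2018), 1--32.

\bibitem{Be} I. D. Berg, \emph{On approximation of normal operators by weighted shifts}, Michigan Math. J. 21 (1974), 377--383.

\bibitem{Do} Y. Domar, \emph{On the existence of a largest subharmonic minorant of a given function}, Ark. Mat. 3 (1957), 429--440.

\bibitem{EZ} A. Eremenko, T. Zhang, \emph{Equilibrium points of logarithmic potentials}, arXiv:2611.17218.

\bibitem{Fr} R. L. Frank, \emph{Cwikel's theorem and the CLR bound}, J. Spectr. Theory 4 (2014), 1--21.

\bibitem{GK} I. C. Gohberg, M. G. Krein, \emph{Introduction to the Theory of Linear Nonselfadjoint Operators}, Amer. Math. Soc., Providence, RI, 1969.

\bibitem{GJWZ} K. Guo, C. Jiang, P. Wang, Z. Zhu, \emph{Invariant subspace problem for trace-class perturbations of subnormal operators}, arXiv:2611.28933.

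\bibitem{Ke} M. V. Keldysh, \emph{On the characteristic values and characteristic functions of certain classes of non-self-adjoint equations}, Dokl. Akad. Nauk SSSR 77 (1951), 11--14.

\bibitem{Mar1} A. S. Markus, \emph{The problem of spectral synthesis for operators with point spectrum}, Izv. Akad. Nauk SSSR Ser. Mat. 34 (1970), 662--688.

\bibitem{Mar2} A. S. Markus, \emph{Introduction to the Spectral Theory of Polynomial Operator Pencils}, Amer. Math. Soc., Providence, RI, 1988.

\bibitem{Mat} V. I. Matsaev, \emph{On a class of completely continuous operators}, Dokl. Akad. Nauk SSSR 139 (1961), 548--551.

\bibitem{MM} V. I. Matsaev, E. Z. Mogul'skii, \emph{On the possibility of weak perturbation of a complete operator up to a Volterra operator}, Dokl. Akad. Nauk SSSR 207 (1972), 534--537.

\bibitem{NTV} F. Nazarov, S. Treil, A. Volberg, \emph{Weak type estimates and Cotlar inequalities for Calder\'on--Zygmund operators on nonhomogeneous spaces}, Internat. Math. Res. Notices (1998), no. 9, 463--487.

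\bibitem{PY} M. Putinar, D. Yakubovich, \emph{Spectral dissection of finite rank perturbations of normal operators}, J. Operator Theory 85 (2021), 45--78.

\bibitem{Ru} M. Rumin, \emph{Spectral density and Sobolev inequalities for pure and mixed states}, Geom. Funct. Anal. 20 (2010), 817--844.

\bibitem{Th} J. E. Thomson, \emph{Approximation in the mean by polynomials}, Ann. of Math. 133 (1991), 477--507.

\bibitem{To1} X. Tolsa, \emph{Painlev\'e's problem and the semiadditivity of analytic capacity}, Acta Math. 190 (2003), 105--149.

\bibitem{To2} X. Tolsa, \emph{Analytic Capacity, the Cauchy Transform, and Non-homogeneous Calder\'on--Zygmund Theory}, Progr. Math. 307, Birkh\"auser, Cham, 2014.

\end{thebibliography}

\end{document}
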